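\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\AND}{\mathsf{AND}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\DISJ}{\mathsf{DISJ}}
\newcommand{\SURJ}{\mathsf{SURJ}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\QMAdt}{\ensuremath{\mathsf{QMA}^{\mathsf{dt}}}}
\newcommand{\QMAcc}{\ensuremath{\mathsf{QMA}^{\mathsf{cc}}}}
\newcommand{\adeg}{\operatorname{adeg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\reg}[1]{\mathsf{#1}}
\newcommand{\eps}{\varepsilon}

\title{Optimal QMA Lower Bounds for Batch Verification and Disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every Boolean function $f$, a QMA query protocol that verifies $m$ instances of $f$ from a $w$-qubit witness must make
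\[
\Omega\bigl(Q(f)\,2^{-w/(2m)}\min\{\sqrt m,\ m/w\}\bigr)
\]
queries, where $Q(f)$ is the quantum query complexity of $f$. In particular, $\sqrt m$ witness qubits never give an asymptotic saving over Grover search. The bound is optimal up to logarithmic factors. It strengthens the bound $\Omega(\adeg_{1-1/m}(f)\sqrt{m/w})$ of Bun, Juvekar, and King, and answers two of their questions. A communication version of the argument shows that the QMA communication complexity of disjointness is $\Theta(\sqrt n)$. This improves Klauck's $\Omega(n^{1/3})$ lower bound and settles a question he posed in 2011.
\end{abstract}

\tableofcontents

\section{Introduction}

A client outsources $m$ computations and gets back $m$ claimed answers, each of which has an easily checked certificate. The server can send all $m$ certificates, or it can send nothing and leave the client to redo the work. How much can a proof of intermediate length save?

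This is the problem of \emph{batch verification}. Interaction allows batch proofs for UP that are much shorter than the list of certificates~\cite{RRR18}, and cryptographic assumptions give short non-interactive batch arguments for NP~\cite{CJJ21}. Bun, Juvekar, and King~\cite{BJK26} recently studied quantum Merlin-Arthur batch proofs in the query and communication models, where lower bounds can be proved unconditionally.

In the query model, denoted \QMAdt, a verifier receives an untrusted witness of $w\ge1$ qubits and makes $q$ quantum queries to its input. To batch verify $f$ is to verify
\[
(\AND_m\circ f^m)(x_1,\dots,x_m)=f(x_1)\wedge\dots\wedge f(x_m).
\]
With no witness at all, $O(\sqrt m\,Q(f))$ queries suffice~\cite{HMW03}. The main theorem of~\cite{BJK26} gives two lower bounds in terms of approximate degree:
\begin{equation}\label{eq:old}
q=\Omega\bigl(\adeg_{1-1/m}(f)\sqrt{m/w}\bigr)\ \text{ if } w=O(m),
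\qquad
q=\Omega\bigl(\adeg_{1/3}(f)\bigr)\ \text{ if } w\le m-3 .
\end{equation}
Its authors ask whether the first bound is tight, and whether one can start from an arbitrary lower bound on $Q(f)$ instead. We show that it is not tight, and that one can. We begin with the consequence for their main example.

\begin{theorem}\label{thm:dnf}
For every $\delta>0$ there are explicit polynomial-size, constant-width DNF formulas $f$ on $n$ bits with the following property. For all $m$ and all $w\le\delta m\log n$, a \QMAdt{} protocol for $\AND_m\circ f^m$ with witness length $w$ makes $\Omega_\delta(n^{1-\delta}\min\{\sqrt m,m/w\})$ queries.
\end{theorem}

The corresponding bound in~\cite{BJK26} is $\widetilde\Omega(n^{1-\delta}\sqrt{m/w})$. Theorem~\ref{thm:dnf} is a special case of our main result.

\begin{theorem}[Main theorem]\label{thm:main}
Let $m,w\ge1$.
\begin{enumerate}
\item For every nonconstant Boolean function $f$, total or partial, a \QMAdt{} protocol for $\AND_m\circ f^m$ with witness length $w$ has query complexity
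\[
q=\Omega\Bigl(Q(f)\cdot2^{-w/(2m)}\cdot\min\{\sqrt m,\ m/w\}\Bigr).
\]
\item If $m\ge5$, there is a partial function $f$ for which this bound is attained to within a factor $O((1+w/m)\log^2m)$.
\end{enumerate}
\end{theorem}

Since $Q(f)=\Omega(\adeg_{1/3}(f))$, Item~1 implies both bounds in~\eqref{eq:old}. It improves on them in three ways. First, it replaces approximate degree by the larger measure $Q(f)$. Second, for $w\le m$ it gains a further factor of $\min\{\sqrt w,\sqrt{m/w}\}$, which is as large as $m^{1/4}$. As a result, for \emph{every} $f$ and every $w\le\sqrt m$, the optimal query cost is exactly $\Theta(\sqrt m\,Q(f))$. Third, it covers all witness lengths. For example, $m\lceil\log n\rceil$ witness bits reduce the query cost of $\AND_m\circ\OR_n^m$ to $O(\sqrt m)$, whereas $(1-\eps)m\log n$ qubits leave it at $\Omega(n^{\eps/2}/\log n)$.

In the communication model \QMAcc, the basic batch verification problem is set disjointness, which asserts the $n$ statements $\neg(x_i\wedge y_i)$. It has a witness-free quantum protocol of cost $O(\sqrt n)$~\cite{AA05} and a classical Merlin-Arthur protocol of cost $O(\sqrt n\log n)$~\cite{AW09}. Klauck~\cite{Kla11} proved a QMA lower bound of $\Omega(n^{1/3})$ and asked whether the two protocols can be combined into a better one. They cannot.

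\begin{theorem}\label{thm:disj}
If a \QMAcc{} protocol for $\DISJ_n$ has witness length $w\ge1$ and exchanges $c$ qubits in $r$ messages, then
\[
c\,(w+r)=\Omega(n).
\]
This holds with arbitrary shared entanglement, and under the promise that the sets share at most one element. In particular, $c=\Omega(\min\{\sqrt n,n/w\})$ and $\QMAcc(\DISJ_n)=\Theta(\sqrt n)$.
\end{theorem}

Klauck's tradeoff was $c=\Omega(\sqrt{n/w})$. The protocols of~\cite{AA05,AW09} match the new one up to a factor $O(\log^2n)$ for all $w\le n$. We also get better bounds for the natural functions considered in~\cite{BJK26}. Here $g$ is the constant-size indexing gadget, and $k\ge2$ is a constant.

\begin{theorem}\label{thm:natural}\
\begin{enumerate}
\item $\QMAdt(\AND_{\sqrt n}\circ\OR_{\sqrt n}^{\sqrt n})=\Omega(n^{3/8})$.
\item $\QMAcc(\SURJ_n\circ g^n)$ and $\QMAcc(k\ED_n\circ g^n)$ are both $\Omega(\sqrt{n/\log n})$.
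\end{enumerate}
\end{theorem}

The exponents obtained in~\cite{BJK26} for these three problems are $1/3$, $3/7$, and $(3k-1)/(7k-1)$. The query analog of Item~2 already follows from the block sensitivity argument of Raz and Shpilka~\cite{RS04}, so only the communication bound is new there.

\subsection{Technical Overview}

The lower bounds in~\cite{Kla11,BJK26} amplify the verifier to error $2^{-\Theta(w)}$~\cite{MW05}, guess the witness, and analyze the resulting algorithm, which makes $O(qw)$ queries. But for $w\le m$, the function $\AND_m$ can be computed to error $2^{-w}$ with $O(\sqrt{mw})$ queries~\cite{BCWZ99}. So even when $f$ is a single bit, this route stops at $\sqrt{m/w}$.

We use the amplified verifier only to \emph{prepare a witness}. Applied to a superposition of true inputs and postselected, it produces a joint state of input and witness that the original verifier accepts. Suppose that $w\le m$. Either $qw=\Omega(m\,Q(f))$, or this preparation has left a constant fraction of the $m$ instances nearly undisturbed. In the second case an adversary matrix for $f$ can turn one undisturbed instance into a false one. The \emph{original} verifier then needs $\Omega(\sqrt m\,Q(f))$ queries to notice the change. The two cases give the two terms of the minimum.

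Both steps use the optimality of the negative-weight adversary bound~\cite{HLS07,Rei11,LMRSS11}. We measure disturbance with a tensor power derived from the adversary matrix. This is a multiplicative adversary in the sense of \v{S}palek~\cite{Spa08}; such conversions underlie the direct product theorems of~\cite{LR13,BKW26}. The matching protocol applies the polynomial check of Aaronson and Wigderson~\cite{AW09} to Shamir secret sharing~\cite{Sha79}.

\subsection{QMA Communication Lower Bounds}

For disjointness we follow the same plan, with information in place of the adversary matrix. If $cw\ll n$, we find accepted witnesses that reveal little about a typical coordinate $i$. Alice can then imitate a change of $x_i$ from $0$ to $1$ by a local operator, and Bob can do the same for $y_i$. Applying both operators gives a cheating witness for an intersecting input.

This is a cut-and-paste argument in the style of Jain, Radhakrishnan, and Sen~\cite{JRS03}. We use the input distribution of~\cite{BJKS04} and Touchette's method of accounting for quantum information~\cite{Tou15}. With the Uhlmann unitaries of~\cite{JRS03}, the error at each message depends on all the information revealed so far, including that in the witness. That is too much for our purposes. We construct bounded operators for which the error depends only on the \emph{change} in information.

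The construction uses Petz's integral representation of relative entropy~\cite{Pet86}. Yao and Zhou~\cite{YZ26} recently brought its quadratic variational form to communication complexity, completing the square to control the effect of a message. They proved the witness-free bound $cr=\Omega(n)$, sharpening~\cite{BGKMT15}. Their proof perturbs the input distribution of a protocol whose initial state is independent of the input. We instead let the minimizers act on purifications, which allows the initial state to depend on the input.

\subsection{Open Questions}
\begin{itemize}
\item The function in Item~2 of Theorem~\ref{thm:main} is partial and depends on $m$ and $w$. For which $f$ can the term $m/w$ be dropped when $w\le m$? Dropping it for $\OR$ would raise Item~1 of Theorem~\ref{thm:natural} to $\Omega(\sqrt n)$.
\item Does Theorem~\ref{thm:main} lift to communication, with $\adeg_{1/3}(f)$ in place of $Q(f)$? We prove only a version for block sensitivity (Corollary~\ref{cor:lift}), which for general $f$ is incomparable with the lifted bounds of~\cite{BJK26}.
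\end{itemize}

\section{Preliminaries}

As in~\cite{BJK26}, the value $-1$ stands for ``true.'' Hilbert spaces are finite-dimensional, and we omit tensor factors of the identity. For operators, $\|\cdot\|$ is the spectral norm and $\|\cdot\|_F$ is the Frobenius norm. A \emph{contraction} is an operator of spectral norm at most $1$. We write $\log$ for the base-$2$ logarithm. Implied constants are absolute unless a dependence is indicated.

\subsection{Quantum query complexity}

A query to $x\in\{-1,1\}^n$ is the unitary $O_x=\sum_{j=0}^nx_j\ket j\bra j$, where $x_0=1$. The acceptance probability of a $q$-query algorithm is a polynomial in $x$ of degree at most $2q$~\cite{BBCMW01}. Hence $Q(f)=\Omega(\adeg_{1/3}(f))$, where $\adeg_\eps(f)$ is the least degree of a polynomial within $\eps$ of $f$ pointwise.

\begin{theorem}[\cite{HLS07,Rei11,LMRSS11}]\label{thm:adv}
Let $f$ be a nonconstant, possibly partial, Boolean function with true inputs $X$ and false inputs $Y$. There are a number $d=\Theta(Q(f))$ and a real $Y\times X$ matrix $\Gamma$ with $\|\Gamma\|=1$ such that, for each $j\in[n]$, the matrix with entries $\Gamma_{yx}\mathbf 1[x_j\ne y_j]$ has norm at most $1/d$.
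\end{theorem}

Let $Z_j$ be the diagonal matrix that multiplies each input by its $j$th bit. Since $x_j-y_j=2x_j\mathbf 1[x_j\ne y_j]$, the theorem gives
\begin{equation}\label{eq:comm}
\|\Gamma Z_j-Z_j\Gamma\|\le2/d .
\end{equation}

\begin{theorem}[\cite{She22}]\label{thm:sherstov}
For every $\delta>0$ there are explicit polynomial-size, constant-width DNF formulas $f$ on $n$ bits with $\adeg_{1/3}(f)=\Omega_\delta(n^{1-\delta})$.
\end{theorem}

\subsection{Quantum Merlin-Arthur protocols}

On input $x$, a verifier appends ancillas to the $w$-qubit witness register $\reg W$, applies a circuit $V_x$, and measures a projector $\Pi$. Its \emph{acceptance operator} on $\reg W$ is $A_x=\bra0V_x^*\Pi V_x\ket0$. We require $\|A_x\|\ge2/3$ on true inputs and $\|A_x\|\le1/3$ on false inputs. The least possible $w+q$ is the \QMAdt{} complexity. We write $\omega$ for the maximally entangled state of $\reg W$ and a second $w$-qubit register $\reg W'$.

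We need in-place amplification in the following form, which is what the analysis of Marriott and Watrous establishes.

\begin{theorem}[\cite{MW05}]\label{thm:mw}
Let $k$ be even, and put $p_k(t)=\Pr[\mathrm{Bin}(k,t)\ge7k/12]$. If a $q$-query verifier has acceptance operators $A_x$, then some $kq$-query verifier has acceptance operators $p_k(A_x)$.
\end{theorem}

The new verifier alternates the measurements $V_x^*\Pi V_x$ and ``the ancillas are zero,'' and counts agreements between consecutive outcomes. By Hoeffding's inequality, $p_k\le e^{-k/72}$ on $[0,1/2]$ and $p_k\ge1-e^{-k/72}$ on $[2/3,1]$.

In a \QMAcc{} protocol, Alice holds $x$ and Bob holds $y$ and $\reg W$. They share a pure state $E$, which includes their workspace. Each party applies unitaries to its own registers, depending on its own input. There are $r$ messages, and in the $t$th a fixed register $\reg C_t$ of $c_t\ge1$ qubits changes hands. Finally Bob measures a projector $\Pi$. The acceptance operator $A_{xy}=\bra EV_{xy}^*\Pi V_{xy}\ket E$ must satisfy the same conditions as before. The communication is $c=\sum_tc_t\ge r$, and the least possible $w+c$ is the \QMAcc{} complexity.

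\subsection{Quantum information}

Entropies $H$ and mutual informations $I$ use natural logarithms. We use the chain rule, strong subadditivity, and the following standard facts~\cite{Wat18}.
\begin{itemize}
\item $I(\reg R:\reg C\mid\reg B)\le2\ln\dim\reg C$.
\item $H(\reg R\mid\reg A)=-H(\reg R\mid\reg B)$ for a pure state on $\reg{RAB}$.
\item $H(\reg R\mid\reg B)\ge H(\reg R)-H(\reg B)$ when $\reg R$ is classical.
\item For positive semidefinite $\rho,\sigma$, the divergence $D(\rho\|\sigma)=\tr\rho(\ln\rho-\ln\sigma)-\tr\rho+\tr\sigma$ is nonnegative and does not increase under partial trace.
\item (Uhlmann.) If vectors $\psi_0,\psi_1$ on $\reg{AB}$ have marginals $\rho_0,\rho_1$ on $\reg B$, then some unitary $U$ on $\reg A$ satisfies $\|U\psi_0-\psi_1\|\le\|\sqrt{\rho_0}-\sqrt{\rho_1}\|_F$.
\end{itemize}

\section{Witness/Query Tradeoffs from the Adversary Bound}

In this section we prove Item~1 of Theorem~\ref{thm:main}. Fix $f$, and take $X,Y,\Gamma,d$ from Theorem~\ref{thm:adv}. Define
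\[
\mathcal H=(\mathbb C^X)^{\otimes m},\qquad
\mathcal K=\bigoplus_{i=1}^m(\mathbb C^X)^{\otimes(i-1)}\otimes\mathbb C^Y\otimes(\mathbb C^X)^{\otimes(m-i)} .
\]
The basis vectors of $\mathcal H$ are the true inputs of $\AND_m\circ f^m$. Those of $\mathcal K$ are the inputs with exactly one false instance. Let $G:\mathcal H\to\mathcal K$ be the map whose $i$th component $\Gamma_i$ applies $\Gamma$ to the $i$th instance. Then $G^*G=\sum_i\Gamma_i^*\Gamma_i$ and $\|G\|\le\sqrt m$.

Let $O=\sum_x\ket x\bra x\otimes O_x$ be the query operator controlled by $\mathcal H$, and let $O'$ be the one controlled by $\mathcal K$. A \emph{$T$-query operator} is a product of $T$ copies of $O$ and any number of contractions that do not act on $\mathcal H$. If $A_x$ are the acceptance operators of a $q$-query verifier, then $A=\sum_x\ket x\bra x\otimes A_x$ is a $2q$-query operator.

The first lemma says that soundness forces $G$ to be small on every accepted state.

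\begin{lemma}\label{lem:sound}
Consider a $q$-query protocol for $\AND_m\circ f^m$, and let $P$ project onto the eigenvectors of $A$ with eigenvalue at least $1/2$. Then $\|GP\|\le24q/d$.
\end{lemma}

\begin{proof}
The operators $O$ and $O'$ are block diagonal in the queried position. On the block for bit $j$ of instance $i$, they apply $Z_j$ to instance $i$. This commutes with $\Gamma_{i'}$ for all $i'\ne i$. So only one component of $G$ contributes to that block of $GO-O'G$, and \eqref{eq:comm} gives $\|GO-O'G\|\le2/d$.

Let $A'$ be the analog of $A$ on $\mathcal K$. It is the same product with $O'$ in place of $O$. Moving $G$ through the $2q$ queries one at a time gives $\|GA-A'G\|\le4q/d$. By soundness, $\|A'\|\le1/3$. Since $A$ commutes with $P$ and has an inverse of norm at most $2$ on the range of $P$,
\[
\|GP\|\le2\|GAP\|\le2\bigl(\|A'GP\|+4q/d\bigr)\le\tfrac23\|GP\|+8q/d .
\]
Rearranging proves the lemma.
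\end{proof}

The second lemma says that making $G$ small takes many queries, even with postselection. Fix a unit vector $u\in\mathbb C^X$ with $\Gamma^*\Gamma u=u$.

\begin{lemma}\label{lem:disturb}
Let $B$ be a $T$-query operator, and suppose that $\Psi=B(u^{\otimes m}\otimes\omega)$ is nonzero. Put $\psi=\Psi/\|\Psi\|$. Then for every $\eta>0$,
\[
\frac{\|G\psi\|^2}{m}+\eta\ \ge\ \|\Psi\|^{2/m}\exp\Bigl(-\frac{4T}{dm\sqrt\eta}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $M=\Gamma^*\Gamma+\eta I$, so that $\|M^{1/2}v\|$ is the norm of the pair $(\Gamma v,\sqrt\eta\,v)$. By~\eqref{eq:comm},
\[
\|M^{1/2}Z_jv\|\le\|(Z_j\Gamma v,\sqrt\eta\,Z_jv)\|+\frac2d\|v\|\le\Bigl(1+\frac2{d\sqrt\eta}\Bigr)\|M^{1/2}v\| .
\]
Taking adjoints gives $\|M^{-1/2}Z_jM^{1/2}\|\le1+2/(d\sqrt\eta)$.

Put $L=(M^{-1/2})^{\otimes m}$. Each block of $O$ acts on at most one instance, so $\|LOL^{-1}\|\le1+2/(d\sqrt\eta)$. The other factors of $B$ commute with $L$. Also $\|Lu^{\otimes m}\|=(1+\eta)^{-m/2}\le1$. Therefore
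\begin{equation}\label{eq:L}
\|L\Psi\|\le e^{2T/(d\sqrt\eta)} .
\end{equation}

Now measure $M$ on each of the $m$ instances of $\psi$, with outcomes $\mu_1,\dots,\mu_m>0$. Their average $\bar\mu$ has expectation $\|G\psi\|^2/m+\eta$. By the AM--GM inequality and Jensen's inequality,
\[
\|L\psi\|^2=\mathbb E\prod_i\mu_i^{-1}\ \ge\ \mathbb E\,\bar\mu^{-m}\ \ge\ (\mathbb E\,\bar\mu)^{-m}.
\]
Combining this with~\eqref{eq:L} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item 1]
Put $\theta=2^{-w/(2m)}$. Let $k=O(w)$ be the least even integer with $e^{-k/72}\le2^{-w-5}$. By Theorem~\ref{thm:mw}, $p_k(A)$ is a $T$-query operator with $T=2kq$. If $T>dm\theta/32$, then $q=\Omega(d\theta m/w)$ and we are done. So assume $T\le dm\theta/32$.

Let $\Psi=p_k(A)(u^{\otimes m}\otimes\omega)$ and $\psi=\Psi/\|\Psi\|$. On every true input $x$, the operator $A_x$ has an eigenvalue of at least $2/3$, so
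\[
\|p_k(A_x)\omega\|^2=2^{-w}\tr p_k(A_x)^2\ge2^{-w-2}.
\]
Hence $\|\Psi\|^2\ge2^{-w-2}$ and $\|\Psi\|^{2/m}\ge\theta^2/4$. Lemma~\ref{lem:disturb} with $\eta=\theta^2/16$ gives
\[
\frac{\|G\psi\|^2}m\ge\frac{\theta^2}4e^{-1/2}-\frac{\theta^2}{16}\ge\frac{\theta^2}{16}.
\]

On the other hand, $\|(I-P)\Psi\|\le2^{-w-5}$, because $p_k$ is at most $2^{-w-5}$ on $[0,1/2]$. Thus $\|(I-P)\psi\|\le2^{-w/2-4}\le\theta/16$. By Lemma~\ref{lem:sound},
\[
\frac{\theta\sqrt m}4\le\|G\psi\|\le\frac{24q}d+\frac{\theta\sqrt m}{16}.
\]
It follows that $q\ge d\theta\sqrt m/128$. Since $d=\Theta(Q(f))$, the proof is complete.
\end{proof}

\section{\texorpdfstring{\QMAdt}{QMA Query} Upper and Lower Bounds}

\subsection{The tradeoff is optimal}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Item 2]
Choose a prime $p$ with $3m<p\le6m$, and put $\ell=\lceil\log p\rceil$. Note that $\ell\le m$. If $w<\max\{\sqrt m,\ell\}$, then $w=O(\sqrt m)$, and the witness-free algorithm of~\cite{HMW03} matches Item~1 for every $f$. Otherwise put
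\[
v=\min\{w,m\},\qquad t=\lfloor v/\ell\rfloor\ge1,\qquad s=2^{\lfloor(w-v)/m\rfloor}\ge2^{w/m-2}.
\]

\emph{The function.} An input to $h$ is the table $(a(z))_{z\ne0}$, written in binary, of a polynomial $a$ over $\mathbb F_p$. It is promised that $\deg a<t$ and $a(0)\in\{0,1\}$. The input is true if $a(0)=0$.

For a uniformly random $a$ with either value of $a(0)$, any $t-1$ table entries are uniform and independent. So every polynomial of degree less than $t$ in the input bits has the same mean on true and false inputs, which gives $Q(h)\ge t/2$. Let $f=\OR_s\circ h^s$. Item~1, applied to the negation of $h$ with an unused one-qubit witness, gives $Q(f)=\Omega(t\sqrt s)$. Therefore
\begin{equation}\label{eq:Qf}
Q(f)\,2^{-w/(2m)}=\Omega(v/\ell).
\end{equation}

\emph{The protocol.} For each instance $i$, the witness names one of its $s$ tables; call the corresponding polynomial $a_i$. The witness also specifies a polynomial $b$ with $\deg b<t$ and $b(0)=0$. This takes at most $m\log s+t\ell\le w$ bits. The verifier picks a random $z\ne0$ and accepts if $b(z)=\sum_ia_i(z)$. This takes $q=m\ell$ queries.

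If all instances are true, the prover names true tables and sends $b=\sum_ia_i$. If some instance is false, then $\sum_ia_i(0)\in\{1,\dots,m\}$ is nonzero in $\mathbb F_p$. Then $b\ne\sum_ia_i$, and the verifier accepts with probability at most $(t-1)/(p-1)\le1/3$.

By~\eqref{eq:Qf}, $q=O(\ell^2Q(f)2^{-w/(2m)}m/v)$. Since $w\ge\sqrt m$, the minimum in Item~1 is $m/w$. The two bounds thus differ by a factor $O(\ell^2w/v)=O((1+w/m)\log^2m)$.
\end{proof}

\subsection{Lower bounds for DNFs and the AND-OR tree}

\begin{proof}[Proof of Theorem~\ref{thm:dnf}]
Take $f$ from Theorem~\ref{thm:sherstov} with $\delta/2$ in place of $\delta$, so that $Q(f)=\Omega_\delta(n^{1-\delta/2})$. If $w\le\delta m\log n$, then $2^{-w/(2m)}\ge n^{-\delta/2}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:total}
Every nonconstant $f$ satisfies $\QMAdt(\AND_m\circ f^m)=\Omega(\min\{m,\sqrt{m\,Q(f)}\})$.
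\end{corollary}

\begin{proof}
If $w\le m$, Theorem~\ref{thm:main} gives either $q=\Omega(\sqrt m\,Q(f))$ or $qw=\Omega(m\,Q(f))$. In both cases $w+q=\Omega(\sqrt{m\,Q(f)})$.
\end{proof}

Item~1 of Theorem~\ref{thm:natural} is the case $m=\sqrt n$ and $f=\OR_{\sqrt n}$, where $Q(f)=\Theta(n^{1/4})$.

\section{Witness/Communication Tradeoffs for Disjointness}

We first construct the local operators, then analyze a single coordinate, and finally average over coordinates. Vectors in this section need not be normalized. A vector $\xi$ is \emph{accepted with weight} $\|\Pi V\xi\|^2$, where $V$ is the evolution of the protocol.

\subsection{Stable local operators}

Let $\psi_0,\psi_1$ be vectors on $\reg{AB}$ with marginals $\rho_0,\rho_1$ on $\reg B$. Put $\bar\rho=(\rho_0+\rho_1)/2$ and
\[
J_{\reg B}(\psi_0,\psi_1)=D(\rho_0\|\bar\rho)+D(\rho_1\|\bar\rho).
\]

\begin{lemma}\label{lem:transport}
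One can assign to each such pair an operator $K_{\reg A}$ on $\reg A$ so that the following hold.
\begin{enumerate}
\item $\|K_{\reg A}\|\le3$ and $\|K_{\reg A}\psi_0-\psi_1\|^2\le2J_{\reg B}$.
\item Let $U_0,U_1$ be unitaries on $\reg A$, and let $V$ be a unitary on $\reg B$. Replacing each $\psi_a$ by $(U_a\otimes V)\psi_a$ replaces $K_{\reg A}$ by $U_1K_{\reg A}U_0^*$.
\item For vectors on $\reg{ACB}$, we have $\|(K_{\reg{AC}}-K_{\reg A})\psi_0\|^2\le2(J_{\reg{CB}}-J_{\reg B})$.
\item Some unitary $U$ on $\reg A$ satisfies $\|U\psi_0-\psi_1\|^2\le2J_{\reg B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\reg A'$ be $\reg A$ with an extra qubit. Put $\psi=\psi_0$ and $\phi=(\ket0\psi_0+\ket1\psi_1)/\sqrt2$. Their marginals on $\reg B$ are $\rho_0$ and $\bar\rho$. For $0<\lambda<1$ and linear maps $L$ from $\reg A$ to $\reg A'$, consider
\[
\mathcal E_\lambda(L)=\lambda\|L\psi-\phi\|^2+(1-\lambda)\|L^*\phi-\psi\|^2 .
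\]
Take Schmidt decompositions $\psi=\sum_i\sqrt{p_i}\ket{a_i}\ket{e_i}$ and $\phi=\sum_j\sqrt{s_j}\ket{a'_j}\ket{e'_j}$, and write $L_{ji}=\bra{a'_j}L\ket{a_i}$. Expanding the squares gives
\[
\mathcal E_\lambda(L)\ge\lambda\|\phi\|^2+(1-\lambda)\|\psi\|^2+\sum_{i,j}\Bigl[(\lambda p_i+(1-\lambda)s_j)|L_{ji}|^2-2\sqrt{p_is_j}\operatorname{Re}\bigl(L_{ji}\langle e'_j|e_i\rangle\bigr)\Bigr],
\]
with equality when $L$ lies in the span of the maps $\ket{a'_j}\bra{a_i}$. So the minimizer of $\mathcal E_\lambda$ with least Frobenius norm is
\[
L_\lambda=\sum_{i,j}\frac{\sqrt{p_is_j}\,\langle e_i|e'_j\rangle}{\lambda p_i+(1-\lambda)s_j}\,\ket{a'_j}\bra{a_i}.
\]
Extend $(e_i)$ and $(e'_j)$ to orthonormal bases, giving the new vectors coefficient zero. With $0/0=0$, the minimum equals
\[
\mathcal E_\lambda(L_\lambda)=\sum_{i,j}|\langle e_i|e'_j\rangle|^2\,\frac{\lambda(1-\lambda)(p_i-s_j)^2}{\lambda p_i+(1-\lambda)s_j}.
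\]
Terms with $s_j=0<p_i$ vanish, because $\rho_0\preceq2\bar\rho$. Taylor's formula for $p\ln p$ now gives Petz's representation
\begin{equation}\label{eq:petz}
\int_0^1\mathcal E_\lambda(L_\lambda)\frac{d\lambda}\lambda=\sum_{i,j}|\langle e_i|e'_j\rangle|^2\Bigl(p_i\ln\frac{p_i}{s_j}-p_i+s_j\Bigr)=D(\rho_0\|\bar\rho).
\end{equation}
We define
\[
\bar L=\int_0^1L_\lambda\,d\lambda,\qquad K_{\reg A}=\sqrt2\,\bra1\bar L .
\]

\textbf{(Part 1)} For unit vectors $\alpha=\sum_i\alpha_ia_i$ and $\beta=\sum_j\beta_ja'_j$,
\[
\bra\beta L_\lambda\ket\alpha=\int_0^\infty\Bigl\langle\sum_i\bar\alpha_i\sqrt{p_i}\,e^{-\tau\lambda p_i}e_i\ \Big|\ \sum_j\bar\beta_j\sqrt{s_j}\,e^{-\tau(1-\lambda)s_j}e'_j\Bigr\rangle\,d\tau .
\]
The squared norms of the two vectors integrate to $1/(2\lambda)$ and $1/(2(1-\lambda))$. By Cauchy--Schwarz, $\|L_\lambda\|\le1/(2\sqrt{\lambda(1-\lambda)})$. Hence $\|\bar L\|\le\pi/2$ and $\|K_{\reg A}\|\le3$. By convexity and~\eqref{eq:petz},
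\[
\|K_{\reg A}\psi_0-\psi_1\|^2\le2\|\bar L\psi-\phi\|^2\le2\int_0^1\|L_\lambda\psi-\phi\|^2d\lambda\le2D(\rho_0\|\bar\rho)\le2J_{\reg B}.
\]

\textbf{(Part 2)} The replacement applies $U_0\otimes V$ to $\psi$ and $\widehat U\otimes V$ to $\phi$, where $\widehat U=\sum_a\ket a\bra a\otimes U_a$. It therefore changes the least-norm minimizer to $\widehat UL_\lambda U_0^*$.

\textbf{(Part 3)} Let $L^{\reg{AC}}_\lambda$ and $L^{\reg A}_\lambda$ be the minimizers for the two cuts. After tensoring with the identity on $\reg C$, the second is a candidate in the first minimization problem, with unchanged value. A quadratic function exceeds its minimum by its quadratic part evaluated at the displacement, so
\[
\lambda\|(L^{\reg A}_\lambda-L^{\reg{AC}}_\lambda)\psi\|^2\le\mathcal E_\lambda(L^{\reg A}_\lambda)-\mathcal E_\lambda(L^{\reg{AC}}_\lambda).
\]
Integrate against $d\lambda/\lambda$. By convexity and~\eqref{eq:petz},
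\[
\|(\bar L^{\reg A}-\bar L^{\reg{AC}})\psi\|^2\le D(\rho_0^{\reg{CB}}\|\bar\rho^{\reg{CB}})-D(\rho_0^{\reg B}\|\bar\rho^{\reg B}).
\]
The corresponding difference for $\rho_1$ is nonnegative, so the right side is at most $J_{\reg{CB}}-J_{\reg B}$. Applying $\sqrt2\bra1$ gives the claim.

\textbf{(Part 4)} Sum the scalar inequality $(\sqrt p-\sqrt s)^2\le p\ln(p/s)-p+s$ as in~\eqref{eq:petz}. This gives $\|\sqrt{\rho_a}-\sqrt{\bar\rho}\|_F^2\le D(\rho_a\|\bar\rho)$ for $a=0,1$. Hence $\|\sqrt{\rho_0}-\sqrt{\rho_1}\|_F^2\le2J_{\reg B}$, and Uhlmann's theorem supplies $U$.
\end{proof}

\subsection{Cheating on one coordinate}

Consider a protocol with $r\ge1$ messages whose inputs are two bits $a,b$. Besides $E$, each party starts with a \emph{data register}. Fix three vectors $\xi_{00},\xi_{10},\xi_{01}$ on the data registers. Run the protocol on input $ab$ from $\xi_{ab}\otimes E$, and let $\xi^t_{ab}$ be the vector after $t$ messages. Put
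\[
\alpha_t=J_{\mathrm{Bob}}(\xi^t_{00},\xi^t_{10}),\qquad\beta_t=J_{\mathrm{Alice}}(\xi^t_{00},\xi^t_{01}),
\]
where the subscript refers to all registers that the party holds at the time. Local steps do not change these quantities.

\begin{lemma}\label{lem:one}
Suppose that on input $11$, every data vector $\xi$ is accepted with weight at most $\frac13\|\xi\|^2$. Suppose also that on input $01$, the vector $\xi_{01}$ is accepted with weight at least $\frac35\|\xi_{01}\|^2$. Then for each $ab\in\{00,10,01\}$,
\[
\|\xi_{ab}\|^2=O\Bigl(\alpha_0+\beta_0+r\sum_{t=1}^r\bigl(|\alpha_t-\alpha_{t-1}|+|\beta_t-\beta_{t-1}|\bigr)\Bigr).
\]
\end{lemma}

\begin{proof}
Put $\eps_t=\sqrt{|\alpha_t-\alpha_{t-1}|}+\sqrt{|\beta_t-\beta_{t-1}|}$ and $\eps=\sqrt{\alpha_0}+\sqrt{\beta_0}+\sum_t\eps_t$. By Cauchy--Schwarz, it suffices to prove $\|\xi_{ab}\|=O(\eps)$. Note that $\sqrt{\alpha_t},\sqrt{\beta_t}\le\eps$ for all $t$. We write $\approx$ for equality up to norm $O(\eps)$.

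At any moment of the protocol, let $\chi_{ab}$ be the current vector on input $ab$. Let $K$ be the operator on Alice's registers that Lemma~\ref{lem:transport} assigns to $(\chi_{00},\chi_{10})$. Let $K'$ be the operator on Bob's registers that it assigns to $(\chi_{00},\chi_{01})$. We claim that the vector
\[
\zeta=KK'\chi_{00}
\]
evolves approximately as the protocol does on input $11$.

Suppose that Alice applies her unitary $U_a$. By Part~2 of Lemma~\ref{lem:transport}, $K$ becomes $U_1KU_0^*$ and $K'$ is unchanged. Since $\chi_{00}$ becomes $U_0\chi_{00}$, the vector $\zeta$ becomes exactly $U_1\zeta$. Bob's steps are symmetric.

Now suppose that $\reg C=\reg C_t$ changes hands, and let $\reg A,\reg B$ be the parties' other registers. Up to sign, the change in $\zeta$ is
\[
(K_{\reg A}K'_{\reg{CB}}-K_{\reg{AC}}K'_{\reg B})\chi_{00}
=K_{\reg A}(K'_{\reg{CB}}-K'_{\reg B})\chi_{00}+K'_{\reg B}(K_{\reg A}-K_{\reg{AC}})\chi_{00},
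\]
because $K'_{\reg B}$ commutes with operators on $\reg{AC}$. By Parts~1 and~3, this has norm at most $3\sqrt2\,\eps_t$. Summing over the messages proves the claim:
\begin{equation}\label{eq:track}
\zeta^{\mathrm{end}}\approx V_{11}\zeta^{\mathrm{start}} .
\end{equation}

At any moment, Part~4 gives unitaries $U$ for Alice and $U'$ for Bob with $U\chi_{00}\approx\chi_{10}$ and $U'\chi_{00}\approx\chi_{01}$. In particular, the norms of the three vectors $\xi_{ab}$ differ by $O(\eps)$. By Part~1,
\begin{equation}\label{eq:uhl}
\zeta-UU'\chi_{00}=K(K'-U')\chi_{00}+U'(K-U)\chi_{00}\approx0 .
\end{equation}

At the start, we may take $U$ and $U'$ to act only on the data registers, since tensoring with $E$ does not change $J$. So $\zeta^{\mathrm{start}}\approx\xi\otimes E$ for the data vector $\xi=UU'\xi_{00}$. This is the cheating witness. By~\eqref{eq:track} and the hypothesis on input $11$,
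\[
\|\Pi\zeta^{\mathrm{end}}\|\le\sqrt{1/3}\,\|\xi_{00}\|+O(\eps).
\]
At the end, \eqref{eq:uhl} gives $\zeta^{\mathrm{end}}\approx U\chi_{01}$. Alice's unitary $U$ commutes with Bob's projector $\Pi$, so
\[
\|\Pi\zeta^{\mathrm{end}}\|\ge\sqrt{3/5}\,\|\xi_{01}\|-O(\eps)\ge\sqrt{3/5}\,\|\xi_{00}\|-O(\eps).
\]
The two bounds give $\|\xi_{00}\|=O(\eps)$, and the other two norms follow.
\end{proof}

\subsection{Witnesses that reveal little}

Fix a protocol as in Theorem~\ref{thm:disj}, and view the sets as strings $x,y\in\{0,1\}^n$. We have $c\ge1$, since the answer depends on Alice's input. Put $k=4w$. For disjoint $x,y$, define $\phi_{xy}=A_{xy}^k\,\omega$, a vector on $\reg W\reg W'$. Then
\begin{equation}\label{eq:norm}
2^{-w}(2/3)^{2k}\le\|\phi_{xy}\|^2\le1 .
\end{equation}
Jensen's inequality, applied to a uniformly random eigenvalue of $A_{xy}$, shows that $\phi_{xy}$ is a good witness:
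\begin{equation}\label{eq:good}
\frac{\bra{\phi_{xy}}A_{xy}\ket{\phi_{xy}}}{\|\phi_{xy}\|^2}=\frac{\tr A_{xy}^{2k+1}}{\tr A_{xy}^{2k}}\ge\bigl(2^{-w}\tr A_{xy}^{2k}\bigr)^{1/(2k)}\ge\frac23\cdot2^{-1/8}>\frac35 .
\end{equation}

Let $S\subseteq[n]$. A string $z\in\{0,1\}^n$ determines a disjoint pair: $x$ equals $z$ on $S$, $y$ equals $z$ on $\bar S$, and all other bits are zero. Define
\[
\Phi_S=2^{-n/2}\sum_z\ket z_{\reg Z}\ket z_{\reg R}\ket{\phi_{xy}}_{\reg W\reg W'},\qquad N_S=\|\Phi_S\|^2 .
\]
Alice holds $\reg Z_S$, Bob holds $\reg Z_{\bar S}\reg W\reg W'$, and $\reg R=\reg R_1\cdots\reg R_n$ is a reference register. By~\eqref{eq:norm}, $\ln(1/N_S)=O(w)$.

\begin{lemma}\label{lem:ent}
In the state $\Phi_S/\sqrt{N_S}$, we have $H(\reg Z_S\reg R_S)=O(cw)$.
\end{lemma}

\begin{proof}
We use a factorization argument as in~\cite{LS09}. Handing over $\reg C_t$ is the map $\sum_h\bra h\otimes\ket h$, a sum of $2^{c_t}$ tensor products of contractions. So $V_{xy}^*\Pi V_{xy}$ is a sum of $4^c$ terms $a(x)\otimes b(y)$, where $a(x)$ and $b(y)$ are contractions on Alice's and Bob's registers.

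Use a separate copy of $E$ for each factor of $A_{xy}^k$. Then $A_{xy}^k$ is a sum of $4^{ck}$ terms $\bra{E^{\otimes k}}a(x)\otimes b(y)\ket{E^{\otimes k}}$, again with contractions $a(x)$ and $b(y)$. Accordingly $\phi_{xy}$ is a sum of $4^{ck}$ terms $(\bra{u_x}\otimes I_{\reg W\reg W'})\ket{v_y}$, where
\[
u_x=a(x)^*E^{\otimes k},\qquad v_y=b(y)(E^{\otimes k}\otimes\omega)
\]
have norm at most $1$.

View $\Phi_S$ as a matrix across the cut between $\reg Z_S\reg R_S$ and the rest. Each term contributes a product of two matrices, one built from the vectors $2^{-|S|/2}u_x$ and one from the vectors $2^{-|\bar S|/2}v_y$. Both have Frobenius norm at most $1$, so their product has trace norm at most $1$. Thus the Schmidt coefficients $\sigma_j$ of the normalized state sum to at most $4^{ck}/\sqrt{N_S}$. By Jensen's inequality,
\[
H(\reg Z_S\reg R_S)=2\sum_j\sigma_j^2\ln(1/\sigma_j)\le2\ln\sum_j\sigma_j=O(cw).\qedhere
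\]
\end{proof}

Run the protocol on $(\Phi_S/\sqrt{N_S})\otimes E$, with each party's unitaries controlled by its part of $\reg Z$. Let $\reg A_t$ and $\reg B_t$ be all of Alice's and Bob's registers after $t$ messages. Define
\[
h^S_{i,t}=\begin{cases}\ln2-H(\reg R_i\mid\reg R_{<i}\reg B_t)&\text{if }i\in S,\\ \ln2-H(\reg R_i\mid\reg R_{>i}\reg A_t)&\text{if }i\notin S.\end{cases}
\]

\begin{lemma}\label{lem:info}
For every $S$ and every $t\in[r]$,
\[
\sum_ih^S_{i,0}=O(cw)\qquad\text{and}\qquad\sum_i|h^S_{i,t}-h^S_{i,t-1}|\le2c_t\ln2 .
\]
\end{lemma}

\begin{proof}
At time $0$ the state $E$ is independent of everything else, so we ignore it. Let $\reg F=\reg Z_{\bar S}\reg R_{\bar S}\reg W\reg W'$. Strong subadditivity and the chain rule give
\[
\sum_{i\in S}h^S_{i,0}\le|S|\ln2-H(\reg R_S\mid\reg F).
\]
Once $\reg Z_S$ is traced out, $\reg R_S$ is classical. By~\eqref{eq:norm}, each of its values has probability at most $2^{-|S|}/N_S$. Hence
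\[
H(\reg R_S\mid\reg F)\ge H(\reg R_S)-H(\reg F)\ge|S|\ln2-\ln(1/N_S)-H(\reg F).
\]
Since $H(\reg F)=H(\reg Z_S\reg R_S)=O(cw)$, the sum over $i\in S$ is $O(cw)$. The same argument, with $\reg R_{\bar S}$ conditioned on $\reg Z_S\reg R_S$, bounds the sum over $i\notin S$.

For the second claim, note that the global state is pure. So $h^S_{i,t}=\ln2+H(\reg R_i\mid\reg R_{<i}\reg B_t)$ when $i\notin S$. Local steps do not change these conditional entropies. Therefore, for every $i$,
\[
|h^S_{i,t}-h^S_{i,t-1}|=I(\reg R_i:\reg C_t\mid\reg R_{<i}\reg B),
\]
where $\reg B$ denotes Bob's registers other than $\reg C_t$ at the moment of transmission. By the chain rule, these terms sum to $I(\reg R:\reg C_t\mid\reg B)\le2c_t\ln2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disj}]
Put $\kappa^S_i=h^S_{i,0}+r\sum_t|h^S_{i,t}-h^S_{i,t-1}|$. By Lemma~\ref{lem:info}, every $S$ satisfies
\begin{equation}\label{eq:kappa}
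\sum_i\kappa^S_i=O(c(w+r)).
\end{equation}

Fix $i$ and a set $S$ not containing $i$, and let $S^+=S\cup\{i\}$. We form a protocol on two bits $a,b$ as follows. Alice's data register is $\reg Z_S\reg R_{>i}$. Bob's consists of $\reg R_{<i}$, $\reg W\reg W'$, and the qubits $\reg Z_j$ with $j\notin S^+$. They run the given protocol with $(x_i,y_i)=(a,b)$, reading the other coordinates from $\reg Z$ as before. Define the data vectors by
\[
\Phi_{S^+}=\frac{\ket{00}_{\reg Z_i\reg R_i}\xi_{00}+\ket{11}_{\reg Z_i\reg R_i}\xi_{10}}{\sqrt2},\qquad
\Phi_S=\frac{\ket{00}_{\reg Z_i\reg R_i}\xi_{00}+\ket{11}_{\reg Z_i\reg R_i}\xi_{01}}{\sqrt2}.
\]
The same $\xi_{00}$ appears in both, since $z_i=0$ means $x_i=y_i=0$ in either case.

On input $11$, every basis state of the data qubits $\reg Z_j$ describes two sets that meet exactly in $i$. So soundness gives the first hypothesis of Lemma~\ref{lem:one}. The second follows from~\eqref{eq:good}.

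In the run from $\Phi_{S^+}$, the state of $\reg R_i\reg R_{<i}\reg B_t$ is $\frac1{2N_{S^+}}\sum_a\ket a\bra a\otimes\rho_a$, where $\rho_a$ is Bob's marginal of $\xi^t_{a0}$. Consequently
\[
h^{S^+}_{i,t}=\frac{D(\rho_0\|\bar\rho)+D(\rho_1\|\bar\rho)}{2N_{S^+}}=\frac{\alpha_t}{2N_{S^+}} .
\]
In the same way, $h^S_{i,t}=\beta_t/(2N_S)$. Lemma~\ref{lem:one} now gives
\[
N_S+N_{S^+}=O\bigl(N_S\,\kappa^S_i+N_{S^+}\,\kappa^{S^+}_i\bigr).
\]
Sum this over all $i$ and all $S\not\ni i$. For each $i$, every subset of $[n]$ occurs exactly once as $S$ or $S^+$. By~\eqref{eq:kappa},
\[
n\sum_SN_S=O\Bigl(\sum_SN_S\sum_i\kappa^S_i\Bigr)=O(c(w+r))\sum_SN_S .
\]
Hence $c(w+r)=\Omega(n)$. The remaining claims follow from $r\le c$ and the $O(\sqrt n)$ upper bound of~\cite{AA05}.
\end{proof}

\subsection{Lower bounds for lifted functions}

In the indexing gadget $g$, Alice holds $u\in\{-1,1\}^2$, Bob holds $(j,\sigma)\in\{1,2\}\times\{-1,1\}$, and the output is $u_j\sigma$. Larger indexing gadgets contain this one.

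\begin{corollary}\label{cor:lift}
Suppose that $f$ has a true input $z\in\{-1,1\}^n$ and $b$ disjoint blocks of positions such that flipping any one block makes $f$ false. Then a \QMAcc{} protocol for $(\AND_m\circ f^m)\circ g^{mn}$ with witness length $w$ has communication $\Omega(\min\{\sqrt{mb},mb/w\})$.
\end{corollary}

\begin{proof}
Start from $m$ copies of $z$, which together have $mb$ blocks. Let $x,y\in\{0,1\}^{mb}$ share at most one element. At each position of the $i$th block, Alice uses $u=(1,(-1)^{x_i})$. Bob uses $j=1+y_i$ and takes $\sigma$ to be the corresponding bit of $z$. The gadgets outside the blocks are fixed to output the bits of $z$. Block $i$ is then flipped exactly when $x_i=y_i=1$, so the composed function is true exactly when $x$ and $y$ are disjoint. Apply Theorem~\ref{thm:disj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:natural}, Item 2]
Both functions read their input as a list of $N=\Theta(n/\log n)$ numbers.

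The function $\SURJ_n$ takes numbers in $[N/2]$ and is true if every value occurs. The list $(1,2,\dots,N/2,N/2,\dots,N/2)$ is true. Overwriting any one of its first $N/2-1$ entries by $N/2$ makes it false.

The function $k\ED_n$ takes numbers in $[N]$ and is true if no value occurs $k$ or more times. A list with $k-1$ ones and otherwise distinct entries is true. Overwriting any one of those other entries by $1$ makes it false.

In both cases, Corollary~\ref{cor:lift} applies with $m=1$ and $b=\Omega(N)$. It gives $w+c=\Omega(\sqrt N)$.
\end{proof}

\end{document}
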